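\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\E}{\mathbb{E}}

\title{A Local Lemma for $(\Delta+1)$-Colourings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the Lov\'asz Local Lemma can be applied to the proper $(\Delta+1)$-colourings of a graph of maximum degree $\Delta$ as if the vertices were coloured independently. The price is an absolute constant and one necessary side condition, and the result holds for arbitrary lists of size $\Delta+1$.

We use it to study a common generalization of frugal and peaceful colourings. For every $b$ we determine, up to a factor $e^{O(b)}$, how many vertices of a neighbourhood must be allowed a colour appearing there more than $b$ times. In particular, the optimal frugality of $(\Delta+1)$-colourings is $(1+o(1))\log\Delta/\log\log\Delta$. We also extend the theorem of Havet, Reed and Sereni on $L(p,1)$-labellings from fixed $p$ to $p$ linear in $\Delta$, and prove a conjecture of Chuet, Dai, Ouyang and Pirot on $h$-conflict-free colourings for all large $h$. The bound $\Delta+O(1)$ of Molloy and Reed on the total chromatic number follows in a few lines.
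\end{abstract}

\section{Introduction}

Every graph of maximum degree $\Delta$ can be properly coloured with $\Delta+1$ colours, and many problems ask what else can be required of the colouring at no cost in colours. Often the requirement limits the repetition of colours in neighbourhoods. For a positive integer $b$, say that a neighbour of $v$ is {\it $b$-exceptional} if its colour appears more than $b$ times on $N(v)$. A proper colouring is {\it $b$-frugal} if no vertex has a $b$-exceptional neighbour. It is {\it $p$-peaceful} if every vertex has at most $p$ neighbours which are $1$-exceptional.

Hind, Molloy and Reed \cite{hmr} showed that $O(b\Delta+\Delta^{1+1/b}/b)$ colours suffice for a $b$-frugal colouring, and that $\Delta+1$ suffice when $b$ is a suitable power of $\log\Delta$. The latter result was later improved as follows.

\begin{theorem}[\cite{mr}]\label{mrtheorem}
Every graph of sufficiently large maximum degree $\Delta$ has an $O(\log\Delta/\log\log\Delta)$-frugal $(\Delta+1)$-colouring.
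\end{theorem}

An example of Alon, given in \cite{hmr}, shows that this is the right order of magnitude. Liu and Reed \cite{lr} proposed counting the exceptional neighbours instead of excluding them, and introduced peaceful colourings. For large $\Delta$, they placed the best $p$ attainable with $\Delta+1$ colours between $(1-e^{-1}-o(1))\Delta$ and $\frac{8000}{8001}\Delta$. They asked whether the first value, which is what independent random colours would give, is the truth.

These upper bounds have the same form as the bound $\Delta+O(1)$ on the total chromatic number \cite{mrtotal} and the proof of the Griggs--Yeh conjecture for large degree \cite{hrs}. Each takes a property which is easy to obtain from independent random colours, and shows that it can still be obtained when the colouring must be proper and only the greedy number of colours is available. Each has needed its own argument. Our main result is a general theorem of this kind.

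Let $G$ be a finite graph in which every vertex $v$ has a list $L(v)$ of $q$ colours. An {\it assignment} is a pair $(v,c)$ with $c\in L(v)$, and we identify a partial $L$-colouring with its set of assignments. A {\it term} $T$ consists of a coefficient $a_T\ge0$ and a nonempty set $F_T$ of assignments. A {\it constraint} is a finite family $W$ of terms, and a colouring $\sigma$ {\it satisfies} $W$ if
$$\sum_{T\in W:\ F_T\subseteq\sigma}a_T<1.$$
To {\it forbid} a partial colouring $F$ is to impose the constraint whose only term has coefficient $1$ and set $F$. Terms in different constraints are always counted separately.

\begin{theorem}\label{main}
There is a constant $K\ge1$ with the following property. Let $G$ be a graph of maximum degree less than $q$, with lists $L(v)$ of size $q$. Give each term $T$ the weight $a_T(K/q)^{|F_T|}$, and consider a finite family of constraints such that:
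\begin{enumerate}
\item[(W1)] the terms of any one constraint have total weight at most $1$;
\item[(W2)] the terms containing any one assignment have total weight at most $1/q$;
\item[(W3)] if $u$ and $v$ are distinct nonadjacent vertices with at least $q/2$ common neighbours, then the terms containing both $(u,c)$ and $(v,c)$ for some $c$ have total weight at most $1/q$.
\end{enumerate}
Then $G$ has a proper $L$-colouring satisfying every constraint. Moreover, such a colouring $\sigma$ can be chosen at random so that $\Pr(F\subseteq\sigma)\le(K/q)^{|F|}$ for every set $F$ of assignments.
\end{theorem}

For forbidden partial colourings, (W1) follows from (W2). Apart from the value of $K$, (W2) is the usual sufficient condition that the Local Lemma \cite{el} gives when $G$ has no edges. Nothing further is assumed about the sizes or overlaps of the forbidden sets.

Condition (W3) cannot be dropped. For large odd $q$, let $G$ be $K_{q+1}$ minus a perfect matching, with equal lists, and forbid every monochromatic colouring of a deleted edge. Then (W1) and (W2) hold, but there is no colouring.

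When $G=K_q$ and the lists are equal, Theorem \ref{main} is essentially the local lemma for permutations of Erd\H{o}s and Spencer \cite{es}. When there are no constraints and the lists are equal, its last sentence is a theorem of Ashvinkumar and Kenney \cite{ak}, which implies the palette sparsification theorem of \cite{ack}. They also showed that the uniform distribution on proper colourings does not have this property, so one cannot simply apply the Local Lemma to it.

We turn to the consequences. Let $p_b(\Delta,q)$ be the least integer $p$ such that every graph of maximum degree at most $\Delta$ has a proper $q$-colouring in which every vertex has at most $p$ neighbours which are $b$-exceptional.

\begin{theorem}\label{exceptional}
There is a $C$ such that for all positive integers $b$, $\Delta$ and $q\ge\Delta+1$,
$$\left\lfloor\Delta\left(\frac{\Delta}{64bq}\right)^b\right\rfloor\le p_b(\Delta,q)<\Delta\left(\frac{C\Delta}{bq}\right)^b.$$
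The upper bound can be attained for all $b$ by a single colouring, from any lists of size $q$.
\end{theorem}

The upper bound forces $p_b(\Delta,q)=0$ when $q\ge C\Delta^{1+1/b}/b$. The lower bound gives $p_b(\Delta,\Delta+1)\ge1$ when $(128b)^b\le\Delta$. We obtain the sharp form of Theorem \ref{mrtheorem}, together with its list version.

\begin{corollary}
Every graph of maximum degree $\Delta$ has a $b$-frugal colouring from any lists of size at least $\max\{\Delta+1,C\Delta^{1+1/b}/b\}$. The least $b$ for which every such graph has a $b$-frugal $(\Delta+1)$-colouring is $(1+o(1))\log\Delta/\log\log\Delta$.
\end{corollary}

Our constants are large. In particular, the upper bound in Theorem \ref{exceptional} says nothing when $b=1$ and $q=\Delta+1$, and we do not answer the question of Liu and Reed about the leading constant in that case.

An {\it $L(p,1)$-labelling} assigns integers to the vertices so that labels differ by at least $p$ at distance one, and are distinct at distance two. Griggs and Yeh \cite{gy} conjectured that the labels $0,\dots,\Delta^2$ suffice when $p=2$ and $\Delta\ge2$. Havet, Reed and Sereni \cite{hrs} proved that they suffice for every fixed $p$ once $\Delta$ is large. We show that $p$ may be linear in $\Delta$. This is the best possible order, as $K_{\Delta+1}$ requires a range of $p\Delta+1$ integers.

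\begin{theorem}\label{labelling}
There is a $C$ such that if $\Delta\ge Cp$, then every graph of maximum degree $\Delta$ has an $L(p,1)$-labelling from any lists of $\Delta^2+1$ integers.
\end{theorem}

Finally, a proper colouring is {\it $h$-conflict-free} if, for every vertex $v$, at least $\min\{h,\deg(v)\}$ colours appear exactly once on $N(v)$. Chuet, Dai, Ouyang and Pirot \cite{cdop} proved that $h\Delta+O(h\log\Delta)$ colours suffice. They conjectured that for each $h$, $h\Delta+1$ colours suffice when $\Delta$ is large. This many are needed for infinitely many $\Delta$ \cite{dop}. We confirm the conjecture for all but finitely many $h$.

\begin{theorem}\label{conflictfree}
There is a $C$ such that for every integer $h$ with $C\le h\le\Delta/C$, every graph of maximum degree $\Delta$ has an $h$-conflict-free $(h\Delta+1)$-colouring.
\end{theorem}

To illustrate how Theorem \ref{main} is used, we recover the bound of \cite{mrtotal}, using the familiar strategy of recolouring the edges which clash with their ends. Take a proper edge-colouring $f$ with $q=\Delta+1$ colours, and a constant $r$ with $K^r\le(r-1)!$. For every vertex $u$ and $r$-set $S\subseteq N(u)$, forbid $\{(v,f(uv)):v\in S\}$. An assignment $(v,c)$ determines $u$, so it lies in at most $q^{r-1}/(r-1)!$ forbidden sets. No forbidden set repeats a colour, so Theorem \ref{main} applies. In the resulting vertex colouring, the edges having the colour of one of their ends form a graph of maximum degree at most $r$. Recolouring them with $r+1$ new colours gives a total colouring with $\Delta+r+2$ colours.

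Section \ref{sec:prelim} contains our probabilistic tools. In Sections \ref{sec:exceptional} to \ref{sec:cf} we deduce Theorems \ref{exceptional}, \ref{labelling} and \ref{conflictfree} from Theorem \ref{main}, which we prove in Section \ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

All our probability spaces are finite. We use two standard inequalities (see \cite{mc}). If $Y$ is a function of $n$ independent trials, each of which can change it by at most one, then $\Pr(Y\le\E Y-t)\le e^{-2t^2/n}$ for $t\ge0$. If $Y$ is a sum of independent indicator variables, then $\Pr(Y\le\E Y/2)\le e^{-\E Y/8}$.

Our main tool is a local lemma for weighted sums of events. For product spaces it is essentially the criterion of Harris and Srinivasan \cite{hs} involving fractional hitting sets. We need a lopsided version in the sense of \cite{es}, so we give a proof.

A {\it test} is an event $A$, together with a finite set $s(A)$ of {\it sites} and a number $p(A)\ge0$. A collection of tests is {\it admissible} if
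$$\E[1_Af]\le p(A)\E[f]$$
whenever $A$ is in the collection and $f$ is a nonnegative, nonincreasing function of the indicators of those tests which share no site with $A$. A {\it test sum} is an expression $\sum_i a_i1_{A_i}$, where the $A_i$ are tests and $a_i\ge0$. Given $0<\theta\le\frac12$, the {\it load} of a summand $a1_A$ is
$$2a\,p(A)(1-\theta)^{-|s(A)|}.$$
The load of a test sum is the total load of its summands. The load on a site is the total load of the summands, in all the sums, whose tests have that site.

\begin{lemma}\label{lll}
Consider finitely many test sums formed from an admissible collection. If every sum has load at most $\frac12$ and every site has load at most $\theta$, then with positive probability all the sums are less than $1$.
\end{lemma}

\begin{proof}
For a set $\mathcal S$ of summands and a test sum $W$, let $W_{\mathcal S}$ be the part of $W$ formed by the summands in $\mathcal S$. Put
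$$f_{\mathcal S}=\prod_W\max\{0,1-W_{\mathcal S}\},\qquad Z(\mathcal S)=\E f_{\mathcal S}.$$
We show by induction on $|\mathcal S|$ that adding a summand of load $x$ to $\mathcal S$ multiplies $Z(\mathcal S)$ by at least $1-x$. It follows that $Z$ is positive on the set of all summands, which proves the lemma.

Let the new summand be $a1_A$, belonging to the sum $W$. Obtain $\mathcal S'$ from $\mathcal S$ by deleting the summands which belong to $W$ or share a site with $A$. Adding $a1_A$ lowers the factor for $W$ by at most $a1_A$, and the product of the other factors is at most $f_{\mathcal S'}$. So $Z(\mathcal S)$ falls by at most
$$a\E[1_Af_{\mathcal S'}]\le a\,p(A)Z(\mathcal S').$$
By induction and the bounds on the loads, $Z(\mathcal S)\ge\frac12(1-\theta)^{|s(A)|}Z(\mathcal S')$. Hence the fall is at most $xZ(\mathcal S)$.
\end{proof}

In a product space, we always take $s(A)$ to be a set of coordinates determining $A$, and $p(A)=\Pr(A)$. Such tests are clearly admissible. We also need the following, whose proof is the switching argument of \cite{es}.

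\begin{lemma}\label{injections}
Let $U_1,\dots,U_m$ be disjoint sets, and let $\Gamma_1,\dots,\Gamma_m$ be sets with $|\Gamma_i|\ge\max\{|U_i|,eq/3\}$. Call the elements of the sets $U_i\times\Gamma_i$ cells. Let $Y$ be the union of independent uniformly random injections $U_i\to\Gamma_i$, viewed as a set of cells. For a set $Q$ of cells, give the event $Q\subseteq Y$ the number $p=(3/q)^{|Q|}$, and the sites $v$ and $(i,c)$ for each $(v,c)\in Q$ with $v\in U_i$. These tests are admissible.
\end{lemma}

\begin{proof}
We may assume that $Q\subseteq Y$ is possible. Since $n(n-1)\cdots(n-r+1)\ge(n/e)^r$, its probability is at most $(3/q)^{|Q|}$.

Let $Q'$ be any possible restriction of $Y$ to the domain of $Q$. Permute each $\Gamma_i$ so that $Q$ becomes $Q'$, the values used only by $Q'$ go to those used only by $Q$, and the values used by neither are fixed. This is a bijection from the outcomes containing $Q$ to those containing $Q'$, and every cell it creates shares a site with $Q$. So it does not decrease any function $f$ as in the definition of admissibility. Thus $\E[f\mid Q\subseteq Y]\le\E[f\mid Q'\subseteq Y]$. Averaging over $Q'$ gives $\E[f\mid Q\subseteq Y]\le\E f$.
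\end{proof}

\section{The Proof of Theorem \ref{exceptional}}\label{sec:exceptional}

We begin with the upper bound. For each vertex $v$ and each $2\le r\le\Delta$ we impose one constraint. It has a term for each monochromatic $L$-colouring of an $r$-subset of $N(v)$, with coefficient $\frac{r!}{q}\left(\frac{q}{10K\Delta}\right)^r$. Such a term has weight $\frac{r!}{q}(10\Delta)^{-r}$.

A constraint has at most $q\binom{\Delta}{r}$ terms, so (W1) holds. An assignment lies in at most $\Delta\binom{\Delta}{r-1}$ terms of size $r$, so the total in (W2) is at most $q^{-1}\sum_{r\ge2}r10^{-r}\le1/q$. Two given vertices have the same colour in at most $\Delta q\binom{\Delta}{r-2}$ terms of size $r$, so the total in (W3) is at most $\Delta^{-1}\sum_{r\ge2}r^210^{-r}\le\frac1{2\Delta}$. This suffices, since (W3) is vacuous unless $q\le2\Delta$.

By Theorem \ref{main}, there is a proper $L$-colouring in which, for every $r\ge2$, each neighbourhood contains fewer than $\frac{q}{r!}\left(\frac{10K\Delta}{q}\right)^r$ monochromatic $r$-sets. Every $b$-exceptional neighbour lies in such a set with $r=b+1$. So each vertex has fewer than
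$$\frac{10K\Delta}{b!}\left(\frac{10K\Delta}{q}\right)^b\le\Delta\left(\frac{100eK^2\Delta}{bq}\right)^b$$
of them.

For the lower bound we use a variant of Alon's example. Let $m$ be a power of two with $4bq/\Delta\le m<8bq/\Delta$. We may assume that the claimed bound is at least $1$, so $\Delta\ge(8m)^b$. Put $s=\lfloor\Delta/m^b\rfloor\ge\Delta/(2m^b)$. Let $A$ consist of $s$ copies of each point of $\mathbb F_m^{b+1}$, let $B$ be the set of affine hyperplanes, and consider the incidence graph between $A$ and $B$. Its degrees are at most $\max\{sm^b,2m^b\}\le\Delta$. Also $|B|\le2m^{b+1}$ and $|A|=sm^{b+1}\ge2bq$.

In any $q$-colouring, at least $|A|/2$ vertices of $A$ have a colour used more than $b$ times on $A$. Since any $b+1$ points lie in a hyperplane, each of these vertices is a $b$-exceptional neighbour of some vertex of $B$. So some vertex of $B$ has at least
$$\frac{|A|}{2|B|}\ge\frac s4\ge\frac{\Delta}{(8m)^b}\ge\Delta\left(\frac{\Delta}{64bq}\right)^b$$
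such neighbours. This proves Theorem \ref{exceptional}.

\section{The Proof of Theorem \ref{labelling}}

Let $q=\Delta^2+1$ and $C=2K^2$. We apply Theorem \ref{main} to the square of $G$, which has maximum degree less than $q$. For every edge $uv$ of $G$, we forbid each pair of assignments $\{(u,c),(v,c')\}$ with $0<|c-c'|<p$.

An assignment lies in at most $2p\Delta$ of these pairs, whose total weight is at most $2p\Delta K^2/q^2\le1/q$. So (W2) holds, and hence so does (W1). No forbidden pair repeats a colour, so (W3) holds. The colouring we obtain is an $L(p,1)$-labelling.

\section{The Proof of Theorem \ref{conflictfree}}\label{sec:cf}

Let $C=1000K^4$ and $q=h\Delta+1$. Let $U$ be the set of vertices of degree greater than $\Delta/4$, and put $S_x=N(x)\cap U$ for every vertex $x$. Call $S_x$ {\it small} if $|S_x|\le h+1$, {\it large} if $|S_x|>4h$, and {\it middling} otherwise.

Define a graph $G^*$ on $U$ by joining two vertices if they are adjacent in $G$, or lie in a small set $S_x$ with $x\notin U$, or lie together in $S_x$ for at least $\Delta/(100K^4h)$ vertices $x$ with $S_x$ middling. Each neighbour $x$ of a vertex $v$ accounts for at most $\max\{h,1+400K^4h^2/\Delta\}=h$ of the degree of $v$ in $G^*$. So $G^*$ has maximum degree less than $q$.

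Suppose that $S_x$ is not small, and put $s=|S_x|$ and $t=\lfloor(s-h)/2\rfloor\ge1$. If $S_x$ receives at least $s-t$ colours, then at least $s-2t\ge h$ of them appear exactly once. To ensure this, we forbid every partial colouring $F$ of $S_x$ which uses exactly $|F|-t-1$ colours, each at least twice.

Such an $F$ can be described by a forest with $t+1$ edges and no isolated vertices, and a colour for each component. Those arising from one forest have total weight at most $(K^2/q)^{t+1}$, and prescribing one assignment divides this bound by $q$. At most $(es^2/t)^t$ forests contain a given edge. Put $y=eK^2s^2/(tq)$. Then $S_x$ contributes at most $sK^2y^t/q^2$ to a total in (W2). It contributes at most $K^2y^t/q$ to a total in (W3), because if $u$ and $v$ have the same colour then the forest can be chosen to contain $uv$.

If $S_x$ is middling, then $y\le44K^2h/\Delta$. If it is large, then $t\ge s/4$ and $y\le11K^2s/(h\Delta)$. In both cases $y\le1/(20K^2)$. As $s\le2th$, we have $sK^2y^t\le h$. A vertex lies in at most $\Delta$ of the sets, so (W2) and (W1) hold. For two vertices which are nonadjacent in $G^*$, the middling sets contribute at most $0.44/q$ to (W3). A large set has $y^t\le2^{1-t}y\le44K^2/(h\Delta)$, so the large sets contribute at most $44K^4/(hq)<0.1/q$. Thus Theorem \ref{main} gives a proper colouring of $G^*$ in which every set $S_x$ that is not small has $h$ colours appearing exactly once.

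We now colour the vertices outside $U$ one at a time. When colouring $v$, we avoid the colours of its neighbours, and also the following colours for each neighbour $x$. If at least $h$ colours currently appear exactly once on $N(x)$, we avoid $h$ of them. Otherwise we avoid all the colours on $N(x)$. In the second case $S_x$ is small, and each coloured vertex of $N(x)-U$ has a colour appearing just once on $N(x)$, so there are at most $2h$ such colours. In all we avoid at most $(2h+1)\Delta/4<q$ colours, so the process succeeds.

Suppose that at the end fewer than $h$ colours appear exactly once on $N(x)$. Then, as above, $\deg(x)\le2h$, so $x\notin U$. Hence $S_x$ is a clique of $G^*$, and all the neighbours of $x$ have different colours. So the colouring is $h$-conflict-free.

\section{The Proof of Theorem \ref{main}}\label{sec:main}

We prove the following slightly stronger existence statement.

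\begin{lemma}\label{free}
In the setting of Theorem \ref{main}, add one {\it free constraint}, which has total weight at most $1$ and is not counted in (W2) or (W3). Then $G$ has a proper $L$-colouring satisfying all the constraints.
\end{lemma}

The last sentence of Theorem \ref{main} follows by duality, as in \cite{tal}. For any probability distribution $(y_F)$ on the nonempty sets of assignments, the terms with coefficients $y_F(q/K)^{|F|}$ form a constraint of weight $1$. So some proper $L$-colouring $\sigma$ satisfying the given constraints has $\sum_{F\subseteq\sigma}y_F(q/K)^{|F|}<1$. By the minimax theorem, there is a distribution on these colourings with $(q/K)^{|F|}\Pr(F\subseteq\sigma)\le1$ for every $F$.

If $q\le K/2$, then the coefficients in each constraint sum to at most $\frac12$, and any proper $L$-colouring will do. So, by taking $K$ large, we may assume that $q$ is as large as we wish. We set
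$$\delta=10^{-3},\qquad\epsilon=\delta^4,\qquad\gamma=\epsilon^2/64.$$

We divide $G$ into near-cliques, which we call blocks, and sparse vertices. We then colour it in four steps. The first colours a small set of vertices so that every sparse vertex has a linear surplus of colours. The second colours a few vertices in each block, so that the rest of the block can be coloured injectively with widely available colours. The third does this, and the fourth colours the remaining sparse vertices. The decomposition and the first step go back to Reed \cite{reed}. The treatment of near-cliques by repeated colours and matchings is in the spirit of \cite{ack,ak,kk}.

The main task is to carry an arbitrary family of constraints through these steps. The weight remaining in a constraint after a step need not be concentrated, so we control it with Lemma \ref{lll}, which uses only expectations.

\subsection{The Blocks}

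For a vertex $v$, let $\bar e(v)$ be the number of nonadjacent pairs in $N(v)$, and let $\ell(v)=\sum_{u\in N(v)}|L(u)-L(v)|$. Call $v$ {\it sparse} if
$$q(q-1-\deg(v))+\bar e(v)+\ell(v)\ge\gamma q^2,$$
and {\it dense} otherwise. We write $N[v]=N(v)\cup\{v\}$.

\begin{lemma}\label{blocks}
There are disjoint sets of vertices, called blocks, which cover the dense vertices, such that for every block $D$ and all $u,v\in D$,
$$\big||D|-q\big|\le\epsilon q,\qquad|N[v]\triangle D|\le\epsilon q,\qquad|L(u)-L(v)|\le\epsilon q.$$
\end{lemma}

\begin{proof}
Put $\beta=\epsilon/4$ and $\rho(u,v)=|N[u]\triangle N[v]|+|L(u)-L(v)|$. As the lists have equal size, $\rho$ is symmetric and satisfies the triangle inequality. Let $v$ be dense, so $|N[v]|>(1-\gamma)q$. We have $\sum_{u\in N(v)}|N[v]-N[u]|=2\bar e(v)$, and $|N[u]-N[v]|\le|N[v]-N[u]|+q-1-\deg(v)$ for every $u$. Hence
\begin{equation}\label{close}
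\sum_{u\in N(v)}\rho(u,v)<4\gamma q^2=\beta^2q^2.
\end{equation}
So all but at most $\beta q$ vertices $u\in N[v]$ have $\rho(u,v)\le\beta q$. If $v'$ is also dense and $\rho(v,v')\le4\beta q$, it follows that some vertex of $N[v]\cap N[v']$ is within $\beta q$ of both, and so $\rho(v,v')\le2\beta q$.

Choose a maximal set of dense vertices at pairwise distance greater than $4\beta q$ under $\rho$, and let the blocks be the closed balls of radius $2\beta q$ around them. These are disjoint, and they cover the dense vertices. If $D$ has centre $v$, then $|N[v]-D|\le\beta q$. Each vertex of $D-N[v]$ has at least $q/2$ neighbours in $N(v)$, so by (\ref{close}) there are at most $2\beta^2q$ such vertices. Thus $|N[v]\triangle D|\le2\beta q$, and the three bounds follow.
\end{proof}

In particular, any two vertices of a block have at least $q/2$ common neighbours.

We need to measure how far a block $D$ is from being an isolated clique with equal lists. For $v\in D$ and $x\ne v$, put
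$$\mu_D(v,x)=\begin{cases}1_{x\in N(v)}&\text{if }x\notin D,\\[2pt] 1_{x\notin N(v)}+|L(v)-L(x)|/|D|&\text{if }x\in D,\end{cases}
\qquad\text{and}\qquad\Phi_D=q+\sum_{v,x}\mu_D(v,x).$$
Let $\phi_D(x)$ be the sum of $\mu_D$ over the ordered pairs containing $x$. Then $\sum_x\phi_D(x)\le2\Phi_D$ for each block $D$, and $\sum_D\phi_D(x)\le2q$ for each vertex $x$.

Among the lists of the vertices of $D$, let $L_D$ be one minimizing $\sum_{v\in D}|L(v)-L_D|$. By averaging,
\begin{equation}\label{phi}
q+\sum_{v\in D}\Big(|D-N[v]|+|N(v)-D|+|L(v)-L_D|\Big)\le\Phi_D.
\end{equation}

\subsection{Safe Sets of Assignments}

The {\it row} of a vertex $v$ is the set of assignments at $v$. The {\it column} $(D,c)$ is the set of assignments of the colour $c$ to vertices of the block $D$. A {\it line} is a row or a column. Given a family of constraints, a {\it group} is either one of the constraints, or the family of all terms meeting one line. A term $T$ lies in at most $1+2|F_T|\le3^{|F_T|}$ groups.

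For a set $R$ of assignments and $k\ge1$, put
$$w_{R,k}(T)=a_T\,k^{|F_T|}\,q^{-|F_T-R|}.$$
We say that $R$ is {\it $k$-safe} if $w_{R,k}$ sums to at most $1$ over every group. Safety is preserved by shrinking $R$ or decreasing $k$, and a $2$-safe colouring satisfies every constraint. The next lemma lets us enlarge a safe set at the cost of a constant factor in $k$.

\begin{lemma}\label{extend}
Let $C,k\ge1$, $0<\theta\le\frac12$ and $k'\ge100C^2k/\theta$. Let $R$ be $k'$-safe, and let $X$ be a random set of assignments. Suppose that we are given an admissible collection of tests, and some {\it auxiliary} test sums, each of load at most $\frac12$, which put load at most $\theta/2$ on every site. Suppose that for every set $Q$ of assignments there is a family $\mathcal A_Q$ of tests such that:
\begin{enumerate}
\item[(E1)] if all auxiliary sums are less than $1$ and $Q\subseteq X$, then some test in $\mathcal A_Q$ occurs;
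\item[(E2)] $\sum_{A\in\mathcal A_Q}2^{|s(A)|}p(A)\le(C/q)^{|Q|}$;
\item[(E3)] for each site $s$, the tests having that site contribute at most $\kappa_s(Q)(C/q)^{|Q|}$ to the sum in (E2), where $\kappa_s$ is a nondecreasing set function with $\sum_T\kappa_s(F_T)w_{R,k'}(T)\le C$.
\end{enumerate}
Then with positive probability all auxiliary sums are less than $1$ and $R\cup X$ is $k$-safe.
\end{lemma}

\begin{proof}
For each group $\mathcal G$, add the test sum
$$W_{\mathcal G}=\sum_{T\in\mathcal G}w_{R,k}(T)\sum_{Q\subseteq F_T-R}q^{|Q|}\sum_{A\in\mathcal A_Q}1_A.$$
For $Q=(F_T-R)\cap X$ we have $w_{R\cup X,k}(T)=w_{R,k}(T)q^{|Q|}$. So by (E1), $R\cup X$ is $k$-safe whenever all the sums are less than $1$.

As $F_T$ is nonempty, $w_{R,z}(T)\le(z/k')w_{R,k'}(T)$ for $z\le k'$. By (E2), the load of $W_{\mathcal G}$ is at most
$$2\sum_{T\in\mathcal G}(2C)^{|F_T|}w_{R,k}(T)\le\frac{4Ck}{k'}\le\frac12.$$
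By (E3), the new sums together put on a site $s$ a load of at most
$$2\sum_T3^{|F_T|}(2C)^{|F_T|}\kappa_s(F_T)w_{R,k}(T)\le\frac{12C^2k}{k'}\le\frac\theta2.$$
So Lemma \ref{lll} applies.
\end{proof}

We always let $\mathcal A_\emptyset$ consist of the sure event, with no sites and $p=1$. Note that (E3) is automatic if the sites are lines and the tests in $\mathcal A_Q$ use only lines meeting $Q$: we let $\kappa_s(Q)$ indicate whether $Q$ meets $s$. Here we identify a vertex with its row. This covers every step but the second.

In the second step, a few vertices of a block $D$ may have to take a colour outside $L_D$, or the colour of a non-neighbour. We must ensure that the first step does not make these choices too expensive, so we add a constraint $W_D$ for each block. For every original term $T$ (including those of the free constraint) and every $(v,c)\in F_T$ with $v\in D$, we put into $W_D$ the following {\it children} of $T$, each with coefficient $a_Tq/\Phi_D$:
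\begin{itemize}
\item if $c\notin L_D$, a term with set $F_T$;
\item for each $u\in D-N[v]$ with $c\in L(u)$, a term with set $F_T\cup\{(u,c)\}$.
\end{itemize}
We call the original constraints together with the $W_D$ the {\it enlarged family}.

In each of our four uses of Lemma \ref{extend}, $C$ and $\theta$ will be absolute constants which do not depend on $K$. So we can put $k_4=2$ and choose $k_3,k_2,k_1,k_0,K$ in this order, each sufficiently large in terms of the previous one.

\begin{lemma}\label{start}
The empty set is $k_0$-safe for the enlarged family.
\end{lemma}

\begin{proof}
Write $w$ for the weight in Theorem \ref{main}, put $w_0=w_{\emptyset,k_0}$, and let $\lambda=\frac1{10}$. As $K$ is large, every original term satisfies $k_0|F_T|^2w_0(T)\le\lambda w(T)$. In particular, each original constraint has $w_0$-weight at most $\lambda$. By (W2), and allowing for the free constraint, the original terms meeting a line have $w$-weight at most $3$.

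A child of $T$ in $W_D$ has $w_0$-weight $qw_0(T)/\Phi_D$ if its set is $F_T$, and $k_0w_0(T)/\Phi_D$ if it gains an assignment. There are at most $|F_T|^2$ children of the first kind and $q|F_T|$ of the second, so all the children of $T$ together have $w_0$-weight at most $2\lambda w(T)$. A child meets only the lines that its parent meets, except perhaps for the row of a gained assignment. The children gaining an assignment at a given vertex $u\in D$ arise from the at most $\epsilon q$ rows of $D-N[u]$, so their $w_0$-weight is at most $\epsilon q\cdot3\lambda/q\le\lambda$. Hence the terms meeting a line have $w_0$-weight at most $3\lambda+6\lambda+\lambda=1$.

It remains to consider $W_D$. The free constraint contributes at most $2\lambda$. For the other constraints, each assignment $(v,c)$ with $c\notin L_D$ contributes at most $\lambda/\Phi_D$ through the first rule, by (W2). Each ordered nonadjacent pair $(v,u)$ contributes at most $\lambda/\Phi_D$ through terms already containing $(u,c)$, by (W3), and at most $\lambda/\Phi_D$ through the remaining terms, by (W2). By (\ref{phi}), the total is at most $5\lambda$.
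\end{proof}

\subsection{Saving Colours at the Sparse Vertices}

\begin{lemma}\label{stepone}
There are absolute constants $\eta>0$ and $\Lambda\ge1$, independent of $K$ and the $k_i$, and a proper partial $L$-colouring $R_1$ such that:
\begin{enumerate}
\item[(i)] $R_1$ is $k_1$-safe for the enlarged family;
\item[(ii)] for every sparse vertex $v$, in every colouring extending $R_1$, at least $\eta q$ colours of $L(v)$ do not appear on $N(v)$;
\item[(iii)] every block $D$ has at most $\epsilon q$ coloured vertices, and the sum of $\phi_D(x)$ over the coloured vertices $x$ of $G$ is at most $\Phi_D/20+\Lambda q$.
\end{enumerate}
\end{lemma}

\begin{proof}
We will have $\eta\le\gamma/2$, so in (ii) we need only consider the sparse vertices with $q-1-\deg(v)<\gamma q/2$. Call these {\it needy}. They satisfy $\bar e(v)+\ell(v)\ge\gamma q^2/2$. We first give every vertex a tentative colour, and then decide which vertices keep theirs.

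\medskip\noindent{\it Choosing tentative colours.}
Choose $t(u)\in L(u)$ uniformly and independently for all $u$. A {\it saving} for $v$ is either a single neighbour $u$ with $t(u)\notin L(v)$, or a pair of nonadjacent neighbours with the same tentative colour. Let $Y_v$ be the largest number of disjoint savings for $v$.

Counting savings of the first kind gives $\E Y_v\ge\ell(v)/q$. Two nonadjacent vertices $u,u'\in N(v)$ receive a common colour which appears nowhere else on $N(v)$ with probability at least
$$\frac{|L(u)\cap L(u')|}{3q^2}\ge\frac{q-|L(u)-L(v)|-|L(u')-L(v)|}{3q^2}.$$
Such pairs are disjoint, so $3\E Y_v\ge(\bar e(v)-\ell(v))/q$. Adding twice the first bound, we get $\E Y_v\ge\gamma q/10$ for needy $v$. One tentative colour affects $Y_v$ by at most one, so
$$\Pr(Y_v<\gamma q/20)\le e^{-\gamma^2q/200}.$$

Put $\theta=\gamma^2/1000$ and $M=\lceil2560/(\gamma\theta)\rceil$. For every needy $v$ we use the two auxiliary sums
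$$1_{Y_v<\gamma q/20}\qquad\text{and}\qquad\frac{40}{\gamma Mq}\sum_{u\in N(v)}\sum_{x\in N(u)}1_{t(u)=t(x)}.$$
The first has load at most $2e^{-\gamma^2q/200+2\theta q}$, and each vertex is a site of fewer than $q$ sums of this kind. Each summand of the second has load at most $320/(\gamma Mq^2)$. Each such sum has at most $q^2$ summands, and each vertex is a site of at most $2q^2$ of these summands in all. So for large $q$, every sum and every site has load at most $\theta/2$.

We apply Lemma \ref{extend} to the enlarged family, with $R=\emptyset$, $X=\{(u,t(u)):u\in V(G)\}$ and $C=2$. The family $\mathcal A_Q$ consists of the event $Q\subseteq X$. By Lemma \ref{start}, we can fix $t$ so that $X$ is $k_1$-safe and the auxiliary sums are less than $1$.

Call $u$ {\it crowded} if more than $M$ of its neighbours have the tentative colour $t(u)$. Every needy vertex has fewer than $\gamma q/40$ crowded neighbours, and so has at least $\gamma q/40$ disjoint savings containing no crowded vertex.

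\medskip\noindent{\it Deciding which colours are kept.}
Let $J$ be the graph on the uncrowded vertices formed by the edges of $G$ which are monochromatic under $t$. It has maximum degree at most $M$. Activate each vertex of $G$ independently with probability $\alpha=\epsilon/100$. Let $R_1$ be the restriction of $t$ to the active vertices of $J$ with no active neighbour in $J$. Then $R_1$ is proper, and (i) holds because $R_1\subseteq X$.

For each needy $v$, greedily select $\lceil\gamma q/(80(M+1)^2)\rceil$ savings in $V(J)$ whose closed neighbourhoods in $J$ are disjoint. Each lies in the domain of $R_1$ with probability at least $\alpha^2(1-\alpha)^{2M}$. These events are independent, and together they depend on at most $q$ activations. Put
$$\eta=\frac{\gamma\alpha^2(1-\alpha)^{2M}}{160(M+1)^2}.$$
The event $B_v$ that fewer than $\eta q$ of the selected savings lie in the domain of $R_1$ has probability at most $e^{-\eta q/4}$. If $B_v$ fails, then (ii) holds for $v$.

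We apply Lemma \ref{lll} with $\theta=\eta/20$. Put $\Lambda=20/\eta$. The test sums are $1_{B_v}$ for each needy $v$, and
$$\frac1{\epsilon q}\sum_{x\in D}1_{x\text{ active}}\qquad\text{and}\qquad\frac{1}{\Phi_D/20+\Lambda q}\sum_x\phi_D(x)1_{x\text{ active}}$$
for each block $D$. Their loads are at most $2e^{-3\eta q/20}$, $8\alpha/\epsilon$ and $160\alpha$ respectively, all less than $\frac12$. The load on a vertex is at most
$$2qe^{-3\eta q/20}+\frac{4\alpha}{\epsilon q}+\frac{8\alpha}{\Lambda}\le\theta.$$
So some outcome satisfies (ii) and (iii).
\end{proof}

From now on, safety refers to the original constraints. All we retain about the $W_D$ is that each has $w_{R_1,k_1}$-weight at most $1$.

\subsection{Preparing the Blocks}

Consider a block $D$, which we mostly omit from the notation. Let $D'$ be its set of uncoloured vertices, and let $n=|D'|$. For $v\in D'$, let $L'(v)$ consist of the colours of $L(v)$ which $R_1$ does not use on $N(v)$. By Lemmas \ref{blocks} and \ref{stepone}, $(1-2\epsilon)q\le n\le(1+\epsilon)q$ and $|L'(v)\triangle L_D|\le4\epsilon q$.

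Call a colour {\it rare} if it is in fewer than $\delta q$ of the lists $L'(v)$, {\it common} if it is missing from fewer than $\delta q$ of them, and {\it medium} otherwise. Let $\Gamma$ be the set of common colours, let $m$ be the number of medium colours, and put
$$j=n-|\Gamma|-m.$$
Each colour of $L_D$ which is not common, and each colour outside $L_D$ which is not rare, contributes at least $\delta q$ to $\sum_{v\in D'}|L'(v)\triangle L_D|\le5\epsilon q^2$. So there are at most $5\delta^3q$ such colours, and therefore
\begin{equation}\label{sizes}
m\le5\delta^3q,\qquad\big||\Gamma|-q\big|\le5\delta^3q,\qquad|L'(v)\triangle\Gamma|\le6\delta^3q,\qquad j\le6\delta^3q.
\end{equation}

If $j\ge1$, the common and medium colours fall $j$ short of colouring $D'$ injectively. We make up the difference by using rare colours or by repeating colours. An {\it escape} at $v\in D'$ is either an assignment $(v,c)$ with $c\in L'(v)$ rare, or an ordered pair $(v,u)$ with $u\in D'-N[v]$. Let $\xi(v)$ be the number of escapes at $v$, and let $\xi=\sum_{v\in D'}\xi(v)$. By (\ref{sizes}), $\xi(v)\le7\delta^3q$.

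\begin{lemma}\label{escapes}
If $j\ge1$, then $\xi\ge jq/2$ and $\Phi_D\le30\Lambda\xi$.
\end{lemma}

\begin{proof}
Let $v\in D'$ have $d$ neighbours in $D'$ and $d'$ uncoloured neighbours outside $D$. Then $|L'(v)|\ge1+d+d'$. Exactly $n-j$ colours are not rare, so
$$\xi(v)\ge(1+d+d')-(n-j)+(n-1-d)=j+d'.$$
Thus $\xi\ge jn\ge jq/2$.

Let $\phi^*$ be the sum of $\phi_D(x)$ over the coloured vertices $x$. For $v\in D'$, let $z(v)$ be $\xi(v)$ plus the number of coloured vertices in $N[v]\triangle D$. Then $\sum_vz(v)\le\xi+\phi^*$. Both $|D-N[v]|$ and $|N(v)-D|$ are at most $z(v)$, and the first of these bounds gives $|D|\le q+z(v)$.

Let $L^*$ consist of the colours which are not rare and those which $R_1$ uses on $D$. Then $|L^*|\le(n-j)+(|D|-n)\le|D|$. A colour of $L(v)-L^*$ is either a rare colour of $L'(v)$ or the colour of a neighbour outside $D$, so $|L(v)-L^*|\le z(v)$. Hence for $u,v\in D'$,
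$$|L(v)-L(u)|=|L(u)\cup L(v)|-q\le|D|+z(u)+z(v)-q\le z(u)+2z(v).$$
So the pairs of uncoloured vertices contribute at most $5\sum_vz(v)$ to $\Phi_D$, and the other pairs contribute at most $\phi^*$. By Lemma \ref{stepone}(iii),
$$\Phi_D\le q+5\xi+6\phi^*\le5\xi+0.3\Phi_D+(1+6\Lambda)q.$$
As $q\le2\xi$, the result follows.
\end{proof}

We now make the following random {\it trials}, independently and in all the blocks.
\begin{itemize}
\item For each medium colour $c$ there is one trial. It picks a uniform vertex $v\in D'$ with $c\in L'(v)$, and outputs $\{(v,c)\}$.
\item If $j\ge1$ there are $j$ further trials, each of which picks a uniform escape. If this is an assignment $(v,c)$, the output is $\{(v,c)\}$. If it is a pair $(v,u)$, the trial picks a uniform colour $c\in\Gamma\cap L'(u)\cap L'(v)$ and outputs $\{(u,c),(v,c)\}$. By (\ref{sizes}), there are at least $q/2$ choices for $c$.
\end{itemize}
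Each output lies within one column. Two outputs {\it clash} if they share a vertex, lie in the same column, or give the same colour to adjacent vertices. Let $X$ be the union of the outputs.

\begin{lemma}\label{steptwo}
With positive probability, no two trials have clashing outputs, $R_1\cup X$ is $k_2$-safe, and for every block $D$ and colour $c$, fewer than $\delta q$ vertices of $D$ have a neighbour outside $D$ which $X$ colours with $c$.
\end{lemma}

\begin{proof}
We apply Lemma \ref{extend} with $\theta=\frac12$, $k'=k_1/2$ and $C=\max\{2/\delta,300\Lambda\}$. The sites are the trials. For a trial $g$ and a nonempty set $P$ of assignments, let $\pi_g(P)$ be the probability that the output of $g$ contains $P$.

By Lemma \ref{escapes}, the expected number of trials picking a given escape is at most $2/q$. So the expected number with a given output of size two is at most $8/q^2$, and each assignment lies in at most $\epsilon q$ such outputs. Considering rare, medium and common colours in turn, we see that
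\begin{equation}\label{spread}
\sum_g\pi_g(P)\le(\delta q)^{-|P|}.
\end{equation}

\medskip\noindent{\it The auxiliary sums.}
The expected number of outputs using a given vertex $v$ is at most $m/(\delta q)+4\xi(v)/q\le6\delta^2$. The expected number in a given column is at most $2\delta$ if its colour is rare, and at most $12\delta^3$ if its colour is common. A column with a medium colour is used by just one trial. So, given a possible output of one trial, the expected number of other trials whose outputs clash with it is at most
$$12\delta^2+2\delta+\frac{2\epsilon q}{\delta q}\le3\delta.$$
For each two trials, we take the indicator that their outputs clash as an auxiliary sum. These put load at most $24\delta$ on each trial. For each block $D$ and colour $c$ we also take
$$\frac1{\delta q}\sum_{v\in D}\ \sum_{x\in N(v)-D}\ \sum_g1_{\text{the output of $g$ contains }(x,c)}.$$
By (\ref{spread}), this has load at most $8\delta^2$. An output has at most two vertices, each with at most $\epsilon q$ neighbours in other blocks, so these sums put load at most $8\delta^3$ on each trial. Thus all the auxiliary loads are below $\frac14$.

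\medskip\noindent{\it The families $\mathcal A_Q$.}
If $Q$ has an assignment outside the blocks, let $\mathcal A_Q$ be empty. Otherwise, split $Q$ into its nonempty intersections with the columns, which we call its {\it pieces}. For each way of choosing distinct trials for the pieces, $\mathcal A_Q$ contains the event that every piece lies in the output of its trial. When there are no clashes, each column contains at most one output, so (E1) holds. By (\ref{spread}), (E2) holds, and so does the first part of (E3) with
$$\kappa_g(Q)=\sum_{\emptyset\ne P\subseteq Q}q^{|P|}\pi_g(P).$$

It remains to show that $\sum_T\kappa_g(F_T)w(T)\le C$, where now $w=w_{R_1,k_1/2}$. Since $|F_T|\le2^{|F_T|}$ and $R_1$ is $k_1$-safe, every column satisfies
\begin{equation}\label{column}
\sum_{T\text{ meeting the column}}|F_T|\,w(T)\le1.
\end{equation}
For the trial of a medium colour, this gives the bound $1/\delta$.

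So let $g$ pick an escape in the block $D$. We add up the contributions of the pairs $(T,O)$, where $O$ is a possible output of $g$ meeting $F_T$. There are three cases.

First suppose that $O=\{(u,c),(v,c)\}$, which has probability at most $4/(\xi q)$. Then $T$ has a child in $W_D$ with set $F_T\cup O$. If $|O\cap F_T|=1$, the contribution is at most $4w(T)/\xi$, and the child has $w$-weight at least $w(T)/\Phi_D$. If $O\subseteq F_T$, the contribution is at most $8qw(T)/\xi$, and the child has $w$-weight $qw(T)/\Phi_D$.

Next suppose that $O=\{(v,c)\}$, where either $c\notin L_D$ or $(u,c)\in R_1$ for some $u\in D$. The contribution is $qw(T)/\xi$. If $c\notin L_D$, then $T$ has a corresponding child with set $F_T$. Otherwise $u$ is not adjacent to $v$, because $c\in L'(v)$, and $T$ has a child with set $F_T\cup\{(u,c)\}$. Either way, the child has $w$-weight at least $qw(T)/\Phi_D$.

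In these two cases, different pairs $(T,O)$ correspond to different children. As $W_D$ has $w$-weight at most $1$, they contribute at most $8\Phi_D/\xi$ in total.

Finally suppose that $O=\{(v,c)\}$, where $c$ is a rare colour of $L_D$ which $R_1$ does not use on $D$. Such a colour is missing from $L'(x)$ for at least $q/2$ vertices $x\in D'$. For each of them, either $c\in L_D-L(x)$ or $c$ appears on $N(x)-D$. By (\ref{phi}), there are at most $2\Phi_D/q$ such colours. By (\ref{column}), each contributes at most $q/\xi$.

The total is therefore at most $10\Phi_D/\xi$, which is at most $300\Lambda$ by Lemma \ref{escapes}. So (E3) holds.
\end{proof}

We fix such an outcome and put $R_2=R_1\cup X$. This is a proper partial $L$-colouring.

\subsection{Completing the Colouring}

For a block $D$, let $D''$ be its set of uncoloured vertices, and let $\Gamma''$ be the set of its common colours which were not used by its trials. Each trial coloured one more vertex than it used common colours, and there were $m+\max\{j,0\}$ trials. So $|D''|\le|\Gamma''|$. By (\ref{sizes}), $0.99q\le|\Gamma''|\le2q$.

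We choose independent uniformly random injections $D''\to\Gamma''$, and use the tests of Lemma \ref{injections}, whose sites are lines. Call a cell $(v,c)\in D''\times\Gamma''$ {\it bad} if $c\notin L'(v)$, or if $R_2-R_1$ gives $c$ to a neighbour of $v$ outside $D$. Each site is involved in at most $2\delta q$ bad cells. For rows this follows from (\ref{sizes}) and Lemma \ref{blocks}. For columns it follows from Lemma \ref{steptwo} and the definition of a common colour.

Take $\theta=\frac12$. For each bad cell, we take the indicator that it is chosen as an auxiliary sum, of load $24/q$. We do the same for each pair of cells giving one colour to adjacent vertices of different blocks. Such a pair has load $288/q^2$, and each site is involved in at most $2\epsilon q^2$ of them. So the load on each site is at most $48\delta+576\epsilon<\frac14$.

Let $X$ be the set of chosen cells which are assignments. Let $\mathcal A_Q$ consist of the test for $Q$ if $Q$ is a set of cells, and let it be empty otherwise. Lemma \ref{extend}, with $C=12$, gives an outcome in which no bad cell and no such pair is chosen, and $R_3=R_2\cup X$ is $k_3$-safe. Thus $R_3$ is a proper partial $L$-colouring which colours every block completely.

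The remaining vertices are all sparse. Since $G$ has maximum degree less than $q$, we can extend $R_3$ to a proper $L$-colouring of $G$. Choose such an extension $\sigma=R_3\cup X$ uniformly at random. By Lemma \ref{stepone}(ii), given the colours of all other vertices, the colour of each remaining vertex is uniform on a set of size at least $\eta q$. So for a set $Q$ of assignments at remaining vertices, the event $Q\subseteq X$ has probability at most $(\eta q)^{-|Q|}$, even conditioned on the colours of all the vertices not appearing in $Q$. Hence these events form an admissible collection of tests, with the rows meeting $Q$ as sites and $p=(\eta q)^{-|Q|}$.

We let $\mathcal A_Q$ consist of this test for such sets $Q$, and let it be empty for all others. Lemma \ref{extend}, with $\theta=\frac12$, $C=2/\eta$ and no auxiliary sums, shows that $\sigma$ can be chosen to be $2$-safe. It then satisfies every constraint. This proves Lemma \ref{free}, and with it Theorem \ref{main}.

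\end{document}
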